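# Persistence of the ground-state superfluid order against weak randomness in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of spin-1/2 hard-core bosons on the square lattice in a quenched random chemical potential is studied analytically. Its superfluid–localization transition has been located numerically, but the superfluid phase itself was not known to survive any randomness. We prove that it does. For every sufficiently small bounded potential, the U(1) symmetry is spontaneously broken, with condensate density at least 1/60. Reflection positivity of the clean model controls finitely many scales. The remaining scales are reached with the Heilmann–Lieb theorem and a percolation estimate for the cost of moving one boson.

## 1 Introduction

The scaling theory of dirty bosons [1] describes a zero-temperature transition from a superfluid to a localized phase. In two dimensions the evidence for it is numerical. Runge [2] and Nishiyama [3] diagonalized the hard-core model on small lattices. The latter obtained the critical randomness $\Delta_c=1.25\pm0.1$, the exponents $\nu=2.3\pm0.6$ and $z=2$, and a critical conductivity. Large-scale Monte Carlo work later gave $\nu=1.20(12)$ and $z=1.85(15)$ [4].

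These analyses presuppose that $\Delta_c>0$. Finite lattices cannot exclude a very long localization length, and in one dimension the same model localizes at any randomness. Order is proved for the clean model [5,6] and for a staggered potential [7]. Those proofs use reflection positivity, which a random potential destroys. Recently Mishra and Senthilkumar [8] carried order from a reflection-positive model to nearby SU(2)-symmetric ones, with non-uniform couplings allowed in $d\ge3$. To our knowledge, no proof covers the two-dimensional dirty boson model.

We consider, on the $L\times L$ torus with $L$ even,

$$H=-\frac12\sum_{\langle xy\rangle}(a_x^\dagger a_y+a_y^\dagger a_x)+\sum_xV_xn_x-\lambda\sum_x(a_x+a_x^\dagger).\tag{1}$$

The bosons are hard-core, and $\lambda>0$ is a symmetry-breaking field that is eventually removed. The ground state $\psi$ is unique, with $\psi(S)>0$ for every set $S$ of occupied sites. Put $m_x=\langle a_x\rangle\in(0,\frac12]$.

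**Theorem.** *There are $\varepsilon>0$ and $\ell_*\le\varepsilon^{-2}$ with the following property. If $\|V\|_\infty\le\varepsilon$, $0<\lambda\le\varepsilon$ and $L\ge\lambda^{-2}$, then every square $Q$ with side between $\ell_*$ and $L$ satisfies*

$$\frac1{|Q|}\sum_{x\in Q}m_x^2\ge\frac1{60}.$$

The model of [3], with $J=1$, has independent $V_x$ uniform on $[-2\sqrt3\Delta,2\sqrt3\Delta]$. Its mean filling is 1/2 by particle–hole symmetry. The theorem therefore gives $\Delta_c\ge\varepsilon/(2\sqrt3)>0$, and it holds for every sample.

Two ideas come from [8]: using reflection positivity on finitely many scales and a current estimate beyond them, and screening a box by a strong transverse field. In [8] the screening is applied to a test field that respects a U(1) symmetry. Our test field breaks the only U(1) available, which we overcome by analytic continuation. Our passage to large scales also differs, since it works directly with the positive wave function.

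Section 2 reviews the tools. Section 3 proves the theorem, and Section 4 discusses it. The screening estimate is proved in the Appendix. Constants $c,C$ never depend on $L$, $V$ or $\lambda$.

## 2 Review: the XY picture and stable polynomials

### 2.1 The XY model and Gaussian domination

With the Pauli operators $X=a+a^\dagger$, $Y=i(a-a^\dagger)$ and $Z=2n-1$, the hopping term is $-\frac14\sum(X_xX_y+Y_xY_y)$. Let $E$ be the ground energy and $K=H-E$. Write $Y(g)=\sum g_xY_x$, and likewise $a(g)$ and $m(g)$. Let $\mu_g$ be the spectral measure of $K$ in the vector $Y(g)\psi$, and put

$$\Gamma_x(\tau)=\langle Y_x\psi,e^{-\tau K}Y_x\psi\rangle=\int e^{-\tau\omega}d\mu_x(\omega).$$

The double commutator gives, for $\|V\|_\infty,\lambda\le1$,

$$\int\omega\,d\mu_g=\sum_{\langle xy\rangle}\Big\langle\tfrac{g_x^2+g_y^2}2X_xX_y-g_xg_yZ_xZ_y\Big\rangle+O(\|V\|_\infty+\lambda)\|g\|_2^2\le C\|g\|_2^2 .\tag{2}$$

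For $V=0$ and any $\lambda\ge0$, reflection positivity gives Gaussian domination [5,9]. If $g=\nabla^*c$ is the divergence of a real function $c$ on the bonds, then

$$H-E\ge Y(g)-2\|c\|_2^2 .\tag{3}$$

For $\lambda>0$, second-order perturbation theory turns this into

$$\int_{\omega>0}\omega^{-1}d\mu_g\le2\|c\|_2^2 .\tag{4}$$

Whenever (2) and (4) hold, they control a single site. Let $g$ be the uniform probability on a square containing $x$, of side $r=\lceil\omega^{-2/3}\rceil$. Averaging over paths gives $\delta_x-g=\nabla^*c$ with $\|c\|_2^2\le2r$. Hence

$$\mu_x((\omega/2,\omega])\le Cr\omega+C/(r^2\omega)\le C\omega^{1/3}.$$

Summing over dyadic intervals, we find, with an absolute constant $C_1$,

$$\Gamma_x(\tau)-\Gamma_x(\infty)\le C_1\tau^{-1/3}\qquad(\tau\ge1).\tag{5}$$

### 2.2 Consequences of the Heilmann–Lieb theorem

A monomer–dimer partition function with nonnegative edge weights has no zero when all monomer activities have positive real part [10]. The XY model is a limit of dimer models [11], and this gives the next lemma.

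**Lemma 1.** *Let $F$ be the trace, or a matrix element between configurations or $\psi$, of a product of factors $e^{-\tau H}$, $1+z_ia_x$ and $1+w_ja_x^\dagger$. For $|\theta|\le\pi/2$, either $F\equiv0$, or $F\ne0$ whenever all $e^{-i\theta}z_i$ and $e^{i\theta}w_j$ have positive real part. For $\theta=0$, the coefficients of $-a_x$ and $-a_x^\dagger$ in $e^{-\tau H}$ may be counted among the variables.*

*Proof.* Write $\psi$ as a limit of multiples of $e^{-\tau H}|\emptyset\rangle$. Replace each $e^{-\tau H}$ by a Trotter product of factors $1+\frac\epsilon2a_x^\dagger a_y$, $e^{-\epsilon V_xn_x}$, $1+\epsilon\lambda a_x$ and $1+\epsilon\lambda a_x^\dagger$.

Draw the time line of each site as a chain of alternately black and white vertices. Give each $a_x^\dagger$ a black vertex and each $a_x$ a white one, adding vertices as needed. A white-to-black edge means "occupied" if it carries a dimer, and a black-to-white edge means "occupied" if it does not. The occupation then changes exactly at vertices not matched along the line, rising at black ones and falling at white ones. The ends are joined for a trace, and otherwise fixed by the boundary configurations.

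Thus hopping factors are extra edges, potentials are edge weights, and the other factors are monomer activities. The number of black minus white monomers is fixed. Rotating the two kinds of activity by $e^{\pm i\theta}$ therefore changes the sum only by a phase. Apply [10]. Hurwitz's theorem covers the limits and the activities on the boundary of the half-planes. ∎

Take $\theta=\pi/2$ and two variables, so that $F=c_0+c_1z+c_2z'+c_3zz'$. Solving $F=0$ for $z'$ gives $c_0c_3\le c_1c_2$ for two annihilators, and $c_0c_3\ge c_1c_2$ for an annihilator and a creator. Define

$$u_S(x)=\frac{(a_x\psi)(S)}{\psi(S)},\qquad v_S(x)=\frac{(a_x^\dagger\psi)(S)}{\psi(S)},$$

and extend both linearly to functions $g$. We obtain

$$\psi(S-w+z)\ge\psi(S)\,v_S(w)\,u_S(z)\qquad(w\in S,\ z\notin S)\tag{6}$$

and $\langle a_xe^{-\tau K}a_y\rangle\le m_xm_y$. For $g\ge0$ the second inequality gives

$$\|e^{-\tau K/2}(a(g)-m(g))\psi\|^2+\|e^{-\tau K/2}(a^\dagger(g)-m(g))\psi\|^2\le\|e^{-\tau K/2}Y(g)\psi\|^2.\tag{7}$$

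Next allow general fields $-\sum(\lambda_x^+a_x^\dagger+\lambda_x^-a_x)$. Index the nonzero ones by $i=(x,\pm)$, with sign $s_i=\pm1$. By Lemma 1, $P=\beta^{-1}\log\operatorname{Tr}e^{-\beta H}$ is analytic for $\operatorname{Re}\lambda_i>0$, and $P_i=\partial P/\partial\lambda_i$ has nonnegative real part there.

At positive fields the Schwarz–Pick lemma gives $\sum_j\lambda_j|P_{ij}|\le P_i$. Gauge invariance gives $P_i=-\sum_js_is_j\lambda_jP_{ij}$. Therefore

$$|P_{ij}|=-s_is_jP_{ij},\qquad\sum_j\lambda_j|P_{ij}|=P_i\tag{8}$$

(compare [8, Lemma 2.3]). As $\beta\to\infty$, this yields $\int\omega^{-1}d\mu_x\le1/\lambda$ for (1), and so

$$\Gamma_x(\tau)\le1/(\lambda\tau).\tag{9}$$

For $V=0$ and $L\ge\lambda^{-2}$, use this susceptibility bound for $\omega\le\lambda^{3/2}$ and the argument for (5) above that frequency. After enlarging $C_1$,

$$\Gamma_x(\tau)\le C_1\tau^{-1/3}\qquad(V=0,\ \tau\ge1).\tag{10}$$

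## 3 Proof of superfluid order

### 3.1 Order on finite scales

Let $L\to\infty$ and $\|V\|_\infty,\lambda\to0$. Subsequential limits of the ground states, and of averages of their translates, are ground states of the clean model on $\mathbb Z^2$. By the Lieb–Robinson bound [12], real-time correlations converge. Hence spectral measures converge weakly, and imaginary-time correlations converge locally uniformly.

Say that a clean ground state $\varrho$ is *dominated* if, for all local unitaries $U$ and all finitely supported $c$, with $g=\nabla^*c$,

$$\varrho(U^*[H,U])\ge\varrho(U^*Y(g)U)-2\|c\|_2^2 .\tag{11}$$

**Lemma 2.** *A dominated state satisfies (4), and hence (5).*

*Proof.* The first-order terms in (11) force $\varrho(Y(g))=0$. Replace $(U,c)$ by $(e^{i\alpha A},\alpha c)$ with $A$ local and self-adjoint. At order $\alpha^2$, in the GNS representation with vector $\Omega$,

$$\langle A\Omega,KA\Omega\rangle\ge i\varrho([Y(g),A])-2\|c\|_2^2 .$$

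Local operators form a core for the generator [13], so this extends to smooth time averages of $Y(g)$. Given a real $\varphi\in C_c^\infty(0,\infty)$, averaging with a real odd kernel produces $A\Omega=-i\varphi(K)Y(g)\Omega$. Thus $\int(2\varphi-\omega\varphi^2)d\mu_g\le2\|c\|_2^2$. Let $\varphi$ increase to $1/\omega$. ∎

**Proposition 3.** *For each $\tau$ there is $s_0$ such that, if $\|V\|_\infty,\lambda\le1/s_0$, the average of $m_x^2+\frac12\Gamma_x(\tau)$ over any square of side at least $s_0$ is at least $0.02$.*

*Proof.* By (7), this quantity dominates the gauge-invariant one

$$A_x=\tfrac12\langle a_x^\dagger e^{-\tau K}a_x+a_xe^{-\tau K}a_x^\dagger\rangle .$$

If the claim fails, averaging over the offending squares gives a translation-invariant clean ground state $\varrho$ with $A_0\le0.02$. Average $\varrho$ over U(1) and the lattice symmetries, so that $\Gamma_0(\tau)=2A_0$.

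Such a state minimizes the energy density [13]. It is also dominated. Indeed, restrict it to a large square regarded as a torus, apply a periodic array of disjoint translates of $U$, and use (3) with the same translates of $c$. The boundary contributes only $O(L)$.

We now follow [5]. Let $e_1=\varrho(X_xX_y)=\varrho(Y_xY_y)$ and $e_3=\varrho(Z_xZ_y)$ for neighbours, and put $\gamma=(\cos k_1+\cos k_2)/2$. Comparison with a product state gives $e_1\ge1/2$. At momentum $k$, the densities in (2) and (4) are $2(e_1-e_3\gamma)$ and at most $1/(2-2\gamma)$. Positivity of the first gives $-e_3\le e_1$.

By Cauchy–Schwarz, the positive-frequency part of the structure factor has density at most $\sqrt{(e_1-e_3\gamma)/(1-\gamma)}$. Hence

$$e_1\le\Gamma_0(\infty)+I\sqrt{e_1},\qquad I=\int\frac{d^2k}{(2\pi)^2}\,\gamma_+\sqrt{\frac{1+\gamma}{1-\gamma}}\le0.65 .$$

This is the integral of [5], whose value is $0.647$. So $2A_0\ge\frac12-0.65/\sqrt2>0.0403$, a contradiction. ∎

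Given $\tau_1$, call $x$ *good* if

$$\Gamma_x(\tau)\le\Gamma_x(\tau_1)+2C_1\tau^{-1/3}\qquad(1\le\tau\le\tau_1),$$

and *bad* otherwise. We need bad sites to be too few to form walls.

**Proposition 4.** *Fix $\tau_1$. If $R$ is large, $\|V\|_\infty,\lambda\le R^{-2}$ and $L\ge100R$, then every square of side $R$ contains at most $(\log R)^{C(\tau_1)}$ bad sites.*

*Proof.* There is $M=M(\tau_1)$ such that, for large $R$, each bad site violates (11) by at least $1/M$. Here $H$ is the true Hamiltonian, $U$ and $c$ are supported within distance $M$ of the site, and $\|c\|_\infty\le M$. Otherwise a sequence of bad sites would produce a dominated limit violating (5).

Take $n$ bad sites in the square at mutual distances greater than $2M+2$. Let $g=\nabla^*c$ be the sum of their test functions, so that $W=\|g\|_1\le CM^3n$. Write $E(\cdot)$ for the lowest eigenvalue. The trial state $\prod U\,\psi$ gives

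$$E(H-Y(g))-E(H)\le-2\|c\|_2^2-n/M .$$

By (3) and Lemma A of the Appendix, the left side is at least

$$-2\|c\|_2^2-4\eta W-C_\eta(1+W)^{1-\theta}\log R .$$

Choose $\eta$ so that $4\eta CM^3\le1/(2M)$. Then $n^\theta\le C(M)\log R$. The total number of bad sites is at most $CM^2$ times the largest such $n$. ∎

### 3.2 Pinned sites

Fix $\tau_0$ such that $(\log\tau_0)^{-10}\le10^{-3}$ and $4C_1\tau^{-1/3}\le(\log\tau)^{-10}$ for $\tau\ge\tau_0$. A site is *$q$-pinned* if

$$\Gamma_x(\tau)\le q(\log\tau)^{-10}\qquad\text{for all }\tau\ge\tau_0 .$$

**Lemma 5.** *Two 2-pinned sites at distance $d\ge\tau_0^2$ satisfy $|\langle Y_xY_y\rangle|\le C(\log d)^{-10}$.*

*Proof.* We use the filter of Hastings and Koma [14]. The mixed spectral measure $\mu_{xy}$ is real. With $\tau=\sqrt d$, split $1=\operatorname{erfc}(\tau\omega)+\operatorname{erf}(\tau\omega)$.

Since $\operatorname{erfc}(s)\le2e^{-s}$, the first part contributes at most $2\sqrt{\Gamma_x(\tau)\Gamma_y(\tau)}$. For the second, use

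$$\operatorname{erf}(\tau\omega)=\frac2\pi\int_0^\infty e^{-t^2/4\tau^2}\frac{\sin\omega t}t\,dt .$$

The Lieb–Robinson bound gives $|\int\sin\omega t\,d\mu_{xy}|=\frac12|\langle[Y_x(t),Y_y]\rangle|\le\min(1,Cte^{Ct-d})$. So the second part is at most $Ce^{-cd}$. ∎

Let $\mathbb P$ be the law of the stationary Markov process $(S_t)$ with distribution $\psi^2$ and rates $|H(S,S')|\psi(S')/\psi(S)$.

**Lemma 6.** *For $g\ge0$,*

$$\mathbb P\big(u_S(g)\le\tfrac12m(g)\big)\le\exp\big(-c\,m(g)^2/\|Y(g)\psi\|^2\big).$$

*The same holds for $v$.*

*Proof.* By Lemma 1, $(e^{za(g)}\psi)(S)/\psi(S)=\prod_l(1+z\alpha_l)$ with $\alpha_l\ge0$ and $\sum\alpha_l=u_S(g)$. For $z=t(-1+i)$ with $t>0$,

$$|1+z\alpha|^2=1-2t\alpha+2t^2\alpha^2\ge e^{-2t\alpha}.$$

Hence

$$\mathbb E\,e^{-2tu_S(g)}\le p(it-t,it+t),\qquad p(z_1,z_2)=\langle e^{-z_2a^\dagger(g)}e^{z_1a(g)}\rangle .$$

The real polynomial $p$ has no zero when both variables lie in the upper half-plane. We bound it by an inequality of Szász type [15].

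The functions $f_j=-\partial_j\log p$ have nonnegative imaginary part there. Each $h_j(\zeta)=f_j(\zeta,\zeta)$ is a rational Pick function, so its partial fractions give $|h_j(it)-h_j(0)|\le t\,h_j'(0)$. Moreover $h_2(0)=-h_1(0)=m(g)$, and

$$\mathcal V:=h_1'(0)+h_2'(0)=2\langle a^\dagger(g)a(g)-a(g)^2\rangle\le2\|Y(g)\psi\|^2,$$

by the inequality used for (7). It follows that $|\log p(it,it)|\le t^2\mathcal V/2$.

The points $(it-s,it+s)$ with $0\le s\le t$ are at bounded hyperbolic distance from $(it,it)$. By Schwarz–Pick, $|f_j-h_j(0)|\le Ct\mathcal V$ at these points. Integration in $s$ gives

$$\log p(it-t,it+t)\le-2t\,m(g)+Ct^2\mathcal V .$$

Apply Markov's inequality and optimize $t$. For $v$, exchange $a$ and $a^\dagger$. ∎

### 3.3 Percolation of unblocked boxes

Take $L_0\ge\max(s_0(\tau_0),10^{20})$, and set $n_k=\lceil L_k^{1/10}\rceil$ and $L_{k+1}=n_kL_k$. For $i\ge j$, the ratio $\log L_i/\log L_j$ lies between $1.1^{i-j}$ and $2\cdot1.1^{i-j}$.

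Lift the torus periodically to $\mathbb Z^2$, and partition $\mathbb Z^2$ into nested *$k$-boxes* of side $L_k$. A $(k+1)$-box has $n_k^2$ children. Their rows and columns are its *lines*.

Fix a level $h$. **No constant in Sections 3.3 and 3.4 depends on $h$.** Consider the hypothesis

> $(\mathrm H_q)$: in every $(h+1)$-box, at least 90% of the rows and 90% of the columns contain only $q$-pinned sites.

In these two sections we assume $(\mathrm H_2)$, $\|V\|_\infty,\lambda\le1/s_0$ and $L\ge\lambda^{-2}$.

A box of level at most $h$ is *solid* if all its sites are 2-pinned. Every higher box is solid. A line is solid if all its boxes are.

The *core* of a solid box $B$ is $B$ itself at levels up to $h$. At higher levels it is the union of the solid lines of the $(h+1)$-boxes in $B$. Let $g_B$ be the uniform probability on the core. Proposition 3 shows that $m_x^2$ averages at least $0.019$ over the core. Since $m_x\le\frac12$,

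$$m(g_B)\ge1/30.\tag{12}$$

Put $\tau_k=L_k^{3/2}$. Fix a large $k$ with $\tau_k<\lambda^{-2}$. Then $L_k\le L^{2/3}$, so all regions used below embed in the torus. Let $j$ be the largest level with $L_j\le(\log L_k)^{1/6}$, and set

$$\sigma=(\log L_j)^{10}\ge ck^{10},\qquad\delta=e^{-\sigma}.$$

The solid $j$-boxes are called *leaves*. A region is *quiet* if no transition touches it during $[0,\delta]$. For a leaf $B$, let $\mathcal G_B$ be the event that $B$ is quiet and that $u_{S_\delta}(g_B)$ and $v_{S_\delta}(g_B)$ both exceed $1/60$.

Given a configuration $S$, a leaf is *blocked* if $\mathbb P(\mathcal G_B\mid S_0=S)<7/8$. A higher solid box is blocked if at least five of its solid children are.

**Lemma 7.** *For $j\le i\le k$, a solid $i$-box is blocked with probability at most $\exp(-c2^{i-j}\sigma)$.*

*Proof.* We use embedded binary trees, as in [16]. Among five children, two do not touch. A blocked box therefore contains a binary tree of $n=2^{i-j}$ blocked leaves. In this tree each leaf has $2^{l-j}$ partners at distance at least $L_l$, for $j\le l<i$. The number of such trees is at most

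$$\prod_{l=j}^{i-1}(n_l^4)^{2^{i-1-l}}\le e^{Cn\log L_j}.$$

Fix a tree and $n'$ of its leaves, and let $g$ be the sum of their $g_B$. Lemma 5 and $1.1^{10}>2$ give $\|Y(g)\psi\|^2\le Cn'/\sigma$. (Pairs closer than $L_j^{1/2}$ inside one leaf have weight $O(1/L_j)$.) By (12) and Lemma 6, the probability that all $n'$ leaves fail the $u$-condition is at most $e^{-cn'\sigma}$. The same holds for $v$.

Let $N$ count the transitions touching these leaves during $[0,\delta]$. Let $T$ be the corresponding off-diagonal part of $-H$, so that $\|T\|\le Cn'L_j^2$. For $\rho\ge1$,

$$\mathbb E\rho^N=\langle\psi,e^{-\delta(K-(\rho-1)T)}\psi\rangle\le e^{\delta\rho\|T\|}.$$

With $\rho=1/(\delta L_j^2)$, the probability that none of them is quiet is at most $(C\delta L_j^2)^{n'}\le e^{-cn'\sigma}$.

If all $n$ leaves are blocked, then with conditional probability at least $1/16$, at least $n/16$ of the events $\mathcal G_B$ fail. At least $n/48$ then fail for the same reason. So a given tree is blocked with probability at most $48\cdot2^ne^{-cn\sigma}$. Sum over trees, using $\sigma\gg\log L_j$. ∎

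Call a line *free* if all its boxes are solid and unblocked. An unblocked solid $(i+1)$-box has at least $0.9n_i-4$ free rows and as many free columns. Define its *centre* recursively, as the centre of the intersection of a chosen free row and free column. A leaf is its own centre.

Two adjacent unblocked solid boxes share a free line crossing their common side. By induction, the centres of adjacent unblocked solid $i$-boxes are joined by a path of at most $4^iL_i$ unblocked leaves.

### 3.4 The current estimate

A solid box $B_l$ of level $l$ is *anchored* if there are solid boxes $B_{l+1},B_{l+2},\dots$ of successive levels with this property. For each $i\ge l$, a path of at most $n_i+1$ solid $i$-boxes leads from $B_i$ to a box in a solid line of $B_{i+1}$.

A site $x$ is anchored if it lies in an anchored 0-box $B_0$, or in a 0-box adjacent to $B_0$. We call $(B_i)$ its *chain*. Note that $\operatorname{dist}(x,B_i)\le CL_i$.

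Every box above level $h$ is anchored, and so is every box in a solid line of an anchored box. Hence each site in the core of an anchored box is anchored through its own ancestors.

**Lemma 8.** *Let $x$ be anchored with chain $(B_i)$, and let $y$ lie in the core of $B_k$. Put $J_{xy}=a_y^\dagger a_x-a_x^\dagger a_y$. For every vector $\phi$,*

$$|\langle\phi,J_{xy}\psi\rangle|\le L_k^{0.6}\|K^{1/2}\phi\|+e^{-ck^{10}}\|\phi\| .$$

*Proof.* We may assume $x\ne y$.

*Open configurations.* Let $D_0$ be a square of side $CL_j$ containing $x$ and $B_j$. Call $S$ *open* if both of the following hold:

- In the chains of $x$ and $y$ from level $j$ to level $k$, no box, connecting path or solid line reached by such a path contains a blocked box of its own level.
- $\mathbb P(D_0\text{ is quiet}\mid S_0=S)\ge7/8$.

At level $i$ the first condition involves $O(n_i)$ boxes. Lemma 7 and the bound on transitions give $\mathbb P(S\text{ is not open})\le e^{-c\sigma}$.

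For open $S$, follow both chains to the centre of $B_k$. This gives a path of unblocked leaves $D_1=B_j,D_2,\dots,D_r\ni y$, with $r\le C4^kL_k$.

*A route for one boson.* Suppose $S$ is open, $x\in S$ and $y\notin S$. Each unblocked leaf contains a hole of $S$. Put $z_0=x$ and $z_r=y$, and choose holes $z_i\in D_i$ for $0<i<r$.

Pass from $S-x+z_i$ to $S-x+z_{i+1}$ by hops inside the connected set $D_i\cup D_{i+1}$. This takes at most $CL_j^4$ hops: on a connected graph with $n$ sites, any two configurations with equal particle number are at most $n^2$ hops apart. Erase loops from the resulting route from $S$ to $S^{xy}=S-x+y$.

*Weights along the route.* Let $\tilde S$ occur at stage $i$, and put $D=D_0\cup D_i\cup D_{i+1}$. Let $w$ be a particle of $S$ in $B_j$, and let $z$ be a hole in the leaf $D_{\max(i,1)}$. Then $\tilde S$ and $S-w+z$ agree outside $D$ and have equal particle numbers in each component of $D$. They are therefore at most $CL_j^4$ hops apart inside $D$.

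Let $H_D$ and $H_{D^c}$ collect the terms of $H$ supported in $D$ and in its complement. Entrywise,

$$e^{-\delta H}\ge e^{-\delta H_D}\otimes e^{-\delta H_{D^c}}.$$

Insert this in $\psi=e^{\delta E}e^{-\delta H}\psi$, and keep one sequence of hops in $e^{-\delta H_D}$. The result is

$$\psi(\tilde S)\ge e^{-CL_j^4\sigma}\,\psi(S)\;\mathbb E\Big[1_{\{D\text{ quiet}\}}\frac{\psi(S_\delta-w+z)}{\psi(S_\delta)}\,\Big|\,S_0=S\Big].$$

Apply (6), and average $w$ and $z$ with the weights $g_B$ of their leaves. With conditional probability at least $1/2$, the region $D$ is quiet and both averages exceed $1/60$. Thus, for large $k$,

$$\psi(\tilde S)\ge e^{-L_j^5}\psi(S).$$

*Counting.* Write $\phi=f\psi$. Then $\|K^{1/2}\phi\|^2$ is at least $\frac12\sum\psi(S')\psi(S'')|f(S')-f(S'')|^2$, summed over all hops $\{S',S''\}$.

A given hop lies on the routes of at most $2^{CL_j^2}$ configurations $S$. The reason is that $S$ is determined outside $D_0$ and a $CL_j$-neighbourhood of the hop. Use Cauchy–Schwarz along each route, together with $L_j^5\le(\log L_k)^{5/6}$:

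$$\sum_{S\text{ open}}\psi(S)^2|f(S^{xy})-f(S)|^2\le L_k^{1+o(1)}\|K^{1/2}\phi\|^2 .\tag{13}$$

Traversing the path backwards gives the same bound with $x$ and $y$ exchanged. Finally,

$$\langle\phi,J_{xy}\psi\rangle=\sum_{S\ni x,\;S\not\ni y}\psi(S)\psi(S^{xy})\,\overline{f(S^{xy})-f(S)} .$$

Terms in which $S$ or $S^{xy}$ is open are bounded by (13) and Cauchy–Schwarz. The other terms sum to at most $2\|\phi\|\,\mathbb P(\text{not open})^{1/2}$. ∎

**Proposition 9.** *There is $\tau_1$, independent of $h$, such that every anchored site satisfies $\Gamma_x(\tau)\le\frac12(\log\tau)^{-10}$ for all $\tau\ge\tau_1$.*

*Proof.* Let $N_k$ be the supremum of $\Gamma_x(\tau_k)^{1/2}$ over anchored sites. Take $k$ large with $\tau_k<\lambda^{-2}$, take $x$ anchored, and put $g=g_{B_k}$. Then

$$\mathcal J:=\sum_yg_yJ_{xy}=a^\dagger(g)a_x-a_x^\dagger a(g).$$

Lemma 8, applied to vectors $\phi=e^{-\tau_kK/2}\chi$, gives

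$$\|e^{-\tau_kK/2}\mathcal J\psi\|\le L_k^{-0.15}+e^{-ck^{10}} .$$

Commute $a^\dagger(g)$ past $a_x$, and use (7) with $\tau=0$:

$$\|(\mathcal J+i\,m(g)Y_x)\psi\|\le2\|Y(g)\psi\|+CL_k^{-2}.$$

The support of $g$ is anchored. Hence $1-e^{-s}\le s$ and (2) give

$$\|Y(g)\psi\|^2\le N_{k+1}^2+C\tau_{k+1}L_k^{-2}\le N_{k+1}^2+CL_k^{-0.35}.$$

Combining these estimates with (12), we obtain

$$N_k\le60N_{k+1}+Ce^{-ck^{10}} .$$

Once $\tau_k\ge\lambda^{-2}$, (9) gives $N_k\le\tau_k^{-1/4}$ directly. Iterating downward yields $N_k\le Ce^{-ck^{10}}$ for all large $k$. The claim follows because $\Gamma_x$ decreases and $\log\tau_{k+1}\le C\cdot1.1^k$. ∎

### 3.5 Switching on the randomness

Define good sites with this $\tau_1$. By Proposition 4, we can fix $h$ so that each $(h+1)$-box contains at most $n_h/10$ bad sites, provided $\varepsilon$ is small enough.

**Lemma 10.** *$(\mathrm H_2)$ implies $(\mathrm H_1)$.*

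*Proof.* A good anchored site is 1-pinned. For $\tau\ge\tau_1$ this is Proposition 9. For $\tau_0\le\tau\le\tau_1$, goodness gives

$$\Gamma_x(\tau)\le\tfrac12(\log\tau_1)^{-10}+2C_1\tau^{-1/3}\le(\log\tau)^{-10}.$$

We claim the following for $l\le h$. If an $l$-box $B$ has only good sites, and is equal or adjacent to an anchored $l$-box $B'$, then all sites of $B$ are 1-pinned.

The case $l=0$ was just proved. For the induction step, note that all children of $B'$ are anchored, which settles the case $B=B'$. Otherwise, follow each line of $B$ away from the common side. Its first box is adjacent to an anchored box, so it is 1-pinned by induction. It is therefore solid, and is anchored through $B'$. Repeating this along the line proves the claim.

Now take a line of an $(h+1)$-box that contains no bad site. It crosses a solid line, and the box at the crossing is anchored. Applying the claim successively in both directions shows that the whole line is 1-pinned. At least 90% of the rows and of the columns contain no bad site. ∎

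*Proof of the theorem.* Fix $L$ and $\lambda$, and replace $V$ by $sV$ with $0\le s\le1$. At $s=0$, every site is 1-pinned by (10).

The ground state depends continuously on $s$. By (9), pinning can fail only for $\tau$ in a fixed compact interval. By periodicity, only finitely many boxes need to be checked. So the set of $s$ satisfying $(\mathrm H_1)$ is closed, and $(\mathrm H_2)$ holds near each of its points. By Lemma 10 this set is also open, so it contains $s=1$.

Thus at least 90% of each $(h+1)$-box consists of pinned $h$-boxes, on which $m_x^2$ averages at least $0.019$. Since $0.9\times0.019>1/60$, the theorem follows for $\ell_*$ large compared with $L_{h+1}$. Finally, decrease $\varepsilon$ so that $\ell_*\le\varepsilon^{-2}$. ∎

## 4 Summary and discussions

We have proved that the two-dimensional hard-core boson ground state stays ordered in every sufficiently weak bounded potential.

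The matrix $\langle a_x^\dagger a_y\rangle$ dominates $m_xm_y$ as a quadratic form. Its largest eigenvalue is therefore at least $L^2/60$, which is Bose–Einstein condensation.

Now let $L\to\infty$ and then $\lambda\to0$ along any subsequence. The limit is a ground state of the zero-field dirty model on $\mathbb Z^2$. On every large square, the in-plane order parameter of [3] satisfies $\langle\mathbf m_{XY}^2\rangle\ge1/900$. This bound is gauge invariant, so it also holds in the U(1)-averaged state. No assumption on the distribution of $V$ was used.

The dimension enters through a comparison of two powers. Moving a boson over a distance $\ell$ meets a resistance $\ell^{1+o(1)}$, by (13). A block of that size fluctuates at a rate $\ell^{-d}$, by (2). For $d=2$ the product tends to zero, whereas for $d=1$ it does not.

The result has definite limits. The threshold $\varepsilon$ comes from compactness and cannot be compared with the estimate $\Delta_c\approx1.25$. Order is defined through a vanishing field, and we do not treat the finite-volume ground state at fixed particle number and $\lambda=0$. We do not bound the stiffness, nor determine $\nu$, $z$ or the critical conductivity. What is established is the ordered phase whose boundary those quantities describe.

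## Appendix: Details of the screening estimate

Let $H_0$ denote (1) with $V=\lambda=0$, and put $\mathcal D(H)=E(H-Y(g))-E(H)$.

**Lemma A.** *For each $\eta\in(0,1]$ there are $\theta>0$ and $C_\eta$ with the following property. Suppose $R\ge2$, $L\ge100R$ and $\|V\|_\infty,\lambda\le R^{-2}$. Let $g$ be real and supported in a square of side $2R$, and put $W=\|g\|_1$. Then*

$$|\mathcal D(H)-\mathcal D(H_0)|\le4\eta W+C_\eta(1+W)^{1-\theta}\log R .$$

*Proof.* *The wall.* Let $\Sigma$ be the boundary of the concentric square of side $10R$. Setting $V=\lambda=0$ on and inside $\Sigma$ changes energies by $O(1)$. Add the wall field $-bX(\Sigma)$. For $b=1/R$, this again costs $O(1)$.

Let $\Pi$ project onto $X=1$ on $\Sigma$, and let $T$ collect the hopping terms touching $\Sigma$. Then

$$T\ge\Pi T\Pi-\Pi-(\|T\|^2+\|T\|)(1-\Pi),\qquad\|T\|\le CR .$$

For $b=CR^2$, the ground energy plus $b|\Sigma|$ is therefore within 1 of the ground energy compressed to $\Pi$. In the compressed system the inside and outside decouple, and the inside is the same for $H$ and $H_0$. It remains to bound the change of $\mathcal D$ as $b$ runs from $1/R$ to $CR^2$.

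*Complex fields.* On the support of $g$, put

$$\lambda_x^\pm=t(|g_x|\pm\zeta g_x),\qquad0<t\le\eta,\quad|\operatorname{Re}\zeta|<1 .$$

Call this set of field indices $I$, and define $G(\zeta)=t\partial_t\,b\partial_bP$.

At $\zeta=0$ we have $0\le P_i\le1$. By Schwarz–Pick, $|P_i|\le C$ at bounded hyperbolic distance from that point. Cauchy's estimate in $b$ then gives $|G|\le CW$ on each compact subset of the strip. All such bounds are uniform in $t$, $b$ and $\beta$.

Let $P(\zeta,\varphi)$ denote $P$ with the fields in $I$ multiplied by $e^{\pm\varphi}$. For real $\zeta$, (8) gives

$$|G(\zeta)|\le\sum_{i\in I,\;j\notin I}\lambda_i\lambda_j|P_{ij}|=\partial_\varphi^2P(\zeta,0).\tag{14}$$

For imaginary $\zeta$ and $\varphi=i\vartheta$, the Hamiltonian is Hermitian. A further rotation by $\pm\alpha$ of the inner fields can be gauged into a twist of size $\alpha/R$ per bond, inside the wall. Its first-order term is odd in $\alpha$, and the remaining even part has norm at most $C\alpha^2$. Convexity of $P$ in the Hamiltonian gives $\partial_\vartheta^2P\ge-C$. Since $P$ is $2\pi$-periodic in $\vartheta$,

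$$|P(\zeta,\varphi)-P(\zeta,0)|\le C\qquad(\zeta,\varphi\in i\mathbb R).\tag{15}$$

*Analytic continuation.* We use the two-constants theorem. If an analytic function on a domain is bounded by $A$, and by $B\le A$ on a segment, then on each compact subset it is bounded by $B^\theta A^{1-\theta}$. The exponent $\theta>0$ depends only on the geometry.

The difference in (15) is at most $C(1+W)$ for $|\zeta|,|\varphi|<\frac12$. Apply the theorem in $\zeta$ and then in $\varphi$. The difference is then at most $C(1+W)^{1-\theta_1}$ for $|\zeta|,|\varphi|\le\frac14$.

By Cauchy's estimate and (14), a bound of the same form holds for $|G|$ on $[-\frac14,\frac14]$. A third application, in the strip, gives

$$|G(-i/\eta)|\le C_\eta(1+W)^{1-\theta_2}.$$

*Integration.* Set $\zeta=-i/\eta$. At $t=\eta$ the inner fields add $-Y(g)-\eta X(|g|)$ to the Hamiltonian. At $t=\eta/(1+W)$ their norm is at most 2.

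Integrate $G$ over this range of $\log t$ and over the range of $\log b$, and let $\beta\to\infty$. The change of $\mathcal D$ is at most

$$2\eta W+4+C_\eta(1+W)^{1-\theta_2}\log(1+W)\log R .$$

Add the bounds for $H$ and $H_0$, and take $\theta=\theta_2/2$. ∎
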